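\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{thmtools,thm-restate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\MV}{MV}
\DeclareMathOperator{\vol}{vol}

\title{Reflecting the arguments of the mixed volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Godbersen's inequality, proved in 2026, states that reflecting $k$ of $n$ copies
of a convex body in $\R^n$ multiplies their mixed volume by at most
$\binom nk$. This paper studies the same question for $n$ unrelated bodies.
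We prove that reflecting any subfamily multiplies the mixed volume by at most
$2^{n-1}$. This is optimal up to a factor of order $\sqrt n$, and it determines
the exponential growth rate of the best constant. For exactly $k$ reflections we
also obtain the constant $\binom nk$ up to a factor
$\sqrt{8k}\,\exp(k^3/(2n^2))$. Whether $\binom nk$ itself always suffices is not
decided here. The proofs reduce the problem to the Perron eigenvalue of a
differential operator attached to a Lorentzian polynomial. We also give
consequences for root counts of Laurent polynomial systems.
\end{abstract}

\section{Introduction}\label{sec:intro}

For convex bodies $K_1,\dots,K_n\subset\R^n$, the \emph{mixed volume}
$\MV(K_1,\dots,K_n)$ is the coefficient of $x_1\cdots x_n$ in the polynomial
$\vol(x_1K_1+\dots+x_nK_n)$. It does not change when all the bodies are
reflected in the origin, but it can change greatly when only some of them are.
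Godbersen \cite{Go} conjectured in 1938 that for a single body $K$,
\begin{equation}\label{eq:godbersen}
  \MV(-K[k],K[n-k])\le\binom nk\MV(K[n]),
\end{equation}
where $[k]$ indicates $k$ repetitions. This refines the difference body
inequality of Rogers and Shephard \cite{RS}. It was proved in 2026 by Kotrbat\'y
and Mouamine \cite{KM}.

Both sides of \eqref{eq:godbersen} make sense for $n$ different bodies. This is
also the situation that occurs in Bernshtein's theorem \cite{Be}, where each
equation has its own Newton polytope. Let $G(n,k)$ be the least constant such
that
\begin{equation}\label{eq:G}
  \MV(-K_1,\dots,-K_k,K_{k+1},\dots,K_n)\le G(n,k)\,\MV(K_1,\dots,K_n)
\end{equation}
for all convex bodies $K_1,\dots,K_n\subset\R^n$. Clearly $G(n,k)=G(n,n-k)$.
Since $-K$ lies in a translate of $nK$, we have $G(n,k)\le n^k$, which is
superexponential when $k$ is near $n/2$. The \emph{polarized Godbersen problem}
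asks for the true size of $G(n,k)$, the natural guess being $\binom nk$.

\begin{example}\label{ex:simplex}
The triangle $\Delta$ with vertices $(0,0),(1,0),(0,1)$ has
$\MV(\Delta,\Delta)=1$. The hexagon $\Delta+(-\Delta)$ has area $3$, so
$\MV(-\Delta,\Delta)=2$. In any dimension, simplices give equality in
\eqref{eq:godbersen}. Hence $G(n,k)\ge\binom nk$, and reflecting half of the
bodies can multiply a mixed volume by a factor of order $2^n/\sqrt n$.
\end{example}

Our goal is to show that no tuple of bodies does much better than the simplices
of this example. The main results are the following two theorems.

\begin{restatable}{theorem}{mainA}\label{thm:A}
For all convex bodies $K_1,\dots,K_n\subset\R^n$ and all signs
$\varepsilon_1,\dots,\varepsilon_n\in\{\pm1\}$,
\[
  \MV(\varepsilon_1K_1,\dots,\varepsilon_nK_n)\le 2^{n-1}\MV(K_1,\dots,K_n).
\]
Consequently $\lim_{n\to\infty}\bigl(\max_kG(n,k)\bigr)^{1/n}=2$.
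\end{restatable}

\begin{restatable}{theorem}{mainB}\label{thm:B}
For $1\le k\le n-1$,
\[
  G(n,k)\le\exp\Bigl(\frac{k^3}{2n^2}\Bigr)\frac{n^n}{k^k(n-k)^{n-k}}.
\]
\end{restatable}

Theorem~\ref{thm:A} settles the exponential growth rate of the worst case. For
an individual $k\le n/2$, the two theorems compare with the guess $\binom nk$ as
follows (see Corollary~\ref{cor:compare}).
\begin{enumerate}
\item If $n-2k=O(\sqrt n)$, then $G(n,k)=O(\sqrt k)\binom nk$.
\item The same estimate holds if $k=O(n^{2/3})$.
\item In all cases, $G(n,k)\le\sqrt{8k}\,(1.035)^n\binom nk$.
\end{enumerate}
We do not prove the equality $G(n,k)=\binom nk$.

The closest earlier results concern a single body. Before \cite{KM},
Artstein-Avidan, Einhorn, Florentin and Ostrover \cite{AEFO} proved
\eqref{eq:godbersen} with the constant $n^n/(k^k(n-k)^{n-k})$. In the first two
ranges above, our theorems extend their bound to $n$ arbitrary bodies, up to a
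bounded factor. Equality cases and higher-order versions of \eqref{eq:godbersen}
are studied in \cite{FPS,FK}, and mixed volume versions of the
Rogers--Shephard inequality were considered by B\"or\"oczky \cite{Bo}.

Two ideas in our proofs come from earlier work. The first step,
Lemma~\ref{lem:exchange}, is the monotonicity argument in $\R^{2n}$ of Kotrbat\'y
and Mouamine, written for different bodies. The induction that differentiates in
one variable and then sets it to zero follows Gurvits's proofs of van der Waerden
type inequalities \cite{Gu08,Gu09}. What we add is the reduction to a Perron
eigenvalue, and the recursions that this eigenvalue satisfies.

In \S\ref{sec:motivation} we explain why the argument for one body does not
extend directly. \S\ref{sec:prelim} collects the tools, and \S\ref{sec:proofs}
contains the proofs. \S\ref{sec:roots} translates the results into root counts,
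and \S\ref{sec:conclusion} describes what is left open.

\section{A geometric motivation}\label{sec:motivation}

The method of \cite{KM} removes the reflections at the price of $n$ auxiliary
bodies $M_1,\dots,M_n$. For $S\subseteq\{1,\dots,n\}$, write $M_S$ for the list
$(M_i)_{i\in S}$. For a list $X$ of $k$ bodies and a list $Y$ of $n-k$ bodies,
we shall see that
\begin{equation}\label{eq:exchange}
  \MV(-X,Y)\,\MV(M_1,\dots,M_n)\le\sum_{|S|=k}\MV(X,M_{S^c})\,\MV(M_S,Y).
\end{equation}
If all the bodies equal $K$, then all $\binom nk$ terms on the right are equal,
and \eqref{eq:godbersen} follows.

For different bodies, the obvious choice is $(M_1,\dots,M_n)=(X,Y)$. Each term
on the right is then a product of two mixed volumes whose multiplicity vectors
have midpoint $(1,\dots,1)$. If the logarithm of the mixed volume were a concave
function of the multiplicities, each term would be at most $\MV(X,Y)^2$. This
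concavity fails, as Gurvits showed for permanents \cite{Gu06}. For instance, put
$E_i=[0,e_i]\subset\R^4$ and
\[
  K_1=E_1+E_2,\quad K_2=E_3+E_4,\quad K_3=E_1+E_3,\quad K_4=E_2+E_4 .
\]
Then $\MV(K_1,K_2,K_3,K_4)=2$, whereas
$\MV(K_1,K_1,K_2,K_2)=\MV(K_3,K_3,K_4,K_4)=4$.

We therefore use \eqref{eq:exchange} for all lists $M_1,\dots,M_n$ drawn from $X$
at once. Together these inequalities bound $\MV(-X,Y)$ by the Perron eigenvalue
of a nonnegative matrix. The Perron eigenvectors are limits of iterations that
preserve the Alexandrov--Fenchel inequalities, and this is what allows us to
estimate the eigenvalue.

\section{Preliminaries}\label{sec:prelim}

A \emph{convex body} is a nonempty compact convex set. The mixed volume is
symmetric, Minkowski linear, continuous and monotone in each argument. It is
invariant when a linear map of determinant $\pm1$ is applied to all arguments,
and it is positive when all arguments have interior points
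\cite[Chapter~5]{Sch}. Let $\mathrm{pr}$ be the projection of $\R^n\times\R^n$
onto the second factor. For bodies $A_i\subset\R^n$ and
$B_i\subset\R^n\times\R^n$, we have \cite[Theorem~5.3.1]{Sch}
\begin{multline}\label{eq:product}
  \MV(A_1\times0,\dots,A_n\times0,B_1,\dots,B_n)\\
  =\MV(A_1,\dots,A_n)\,\MV(\mathrm{pr}B_1,\dots,\mathrm{pr}B_n).
\end{multline}
In particular, a mixed volume in $\R^n\times\R^n$ vanishes if more than $n$ of
its arguments lie in the same factor.

A \emph{form} is a real homogeneous polynomial. We call it \emph{positive} if
every monomial of its degree has a positive coefficient. We write
$\partial_i=\partial/\partial x_i$, use multi-index notation, and write
$v\preceq w$ if $w-v$ has nonnegative coefficients. Only the following properties
of \emph{Lorentzian} forms will be used.

\begin{theorem}[Br\"and\'en and Huh {\cite[\S2 and Theorem 4.1]{BH}}]
\label{thm:BH}
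\leavevmode
\begin{enumerate}
\item For convex bodies $K_i\subset\R^n$, the form $\vol(\sum_ix_iK_i)$ is
Lorentzian.
\item The class of Lorentzian forms is closed under products, derivatives in
nonnegative directions, and linear substitutions with nonnegative coefficients.
The last operation includes setting a variable to zero.
\item A Lorentzian form has nonnegative coefficients. If it is quadratic, its
Hessian has at most one positive eigenvalue.
\end{enumerate}
\end{theorem}

\begin{theorem}[Perron and Frobenius, see {\cite[Chapter 8]{HJ}}]\label{thm:PF}
Let $T$ be an irreducible nonnegative matrix with positive diagonal, and let
$\rho$ be its spectral radius. Then $\rho>0$, and there are a positive vector $u$
and a positive covector $Q$ with $Tu=\rho u$ and $QT=\rho Q$. Moreover,
$\rho^{-m}T^mv\to\frac{Q(v)}{Q(u)}\,u$ as $m\to\infty$, for every $v$.
\end{theorem}

For $k\ge1$, we call $g$ \emph{admissible of order $k$} if it is a positive
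Lorentzian form of degree $k$ in the $k$ variables $x_1,\dots,x_k$. For such a
form, put
\[
  V(g)=\partial_1\cdots\partial_k\,g,\qquad
  T_g\,v=\partial_1\cdots\partial_k\,(g\,v).
\]
The operator $T_g$ preserves degrees. Let $\rho_d(g)$ be its spectral radius on
forms of degree $d$ in $x_1,\dots,x_k$. If $g=\sum_a g_ax^a$ and
$\one=(1,\dots,1)$, then
\[
  T_g\,x^p=\sum_a g_a\prod_{i=1}^k(p_i+a_i)\;x^{p+a-\one}.
\]
The term $a=\one$ shows that the matrix of $T_g$ in the monomial basis has
positive diagonal. If $p_j\ge1$ and $i\ne j$, the term $a=\one+e_i-e_j$ gives a
positive coefficient to $x^{p+e_i-e_j}$. The matrix is therefore irreducible, and
Theorem~\ref{thm:PF} applies in each degree. Directly from the definition,
\begin{equation}\label{eq:base}
  \rho_0(g)=V(g)\ \text{ for all }k,\qquad
  \rho_d(g)=(d+1)V(g)\ \text{ for }k=1.
\end{equation}

\section{Proofs of the main results}\label{sec:proofs}

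We first bound the reflected mixed volume by $\rho_{n-k}(g)$, for a form $g$
whose $V(g)$ is the unreflected mixed volume. We then compare the eigenvalues of
$g$ with those of an admissible form of order $k-1$. Both theorems follow by
induction.

\subsection{From reflections to eigenvalues}

\begin{lemma}\label{lem:exchange}
Inequality \eqref{eq:exchange} holds for all lists $X=(X_1,\dots,X_k)$,
$Y=(Y_1,\dots,Y_{n-k})$ and $(M_1,\dots,M_n)$ of convex bodies in $\R^n$.
\end{lemma}

\begin{proof}
Let $W$ be the mixed volume in $\R^n\times\R^n$ of the $2n$ bodies
\[
  X_i\times0,\qquad 0\times Y_j,\qquad \widehat M_l=\{(z,z)\mid z\in M_l\}.
\]
The map $(z,w)\mapsto(z,w-z)$ has determinant one and sends $\widehat M_l$ to
$M_l\times0$. The images of the other bodies project onto $-X_i$ and $Y_j$. By
\eqref{eq:product}, $W$ equals the left side of \eqref{eq:exchange}.

On the other hand, $\widehat M_l\subseteq(M_l\times0)+(0\times M_l)$. Use
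monotonicity and expand by linearity. In each term, let $S$ be the set of $l$ for
which $0\times M_l$ is chosen. The term vanishes unless $|S|=k$. In that case it
equals $\MV(X,M_{S^c})\MV(M_S,Y)$, again by \eqref{eq:product}.
\end{proof}

\begin{proposition}\label{pro:reduction}
Let $K_1,\dots,K_n\subset\R^n$ be convex bodies with interior points, and let
$1\le k\le n-1$. There is an admissible form $g$ of order $k$ such that
\[
  V(g)=\MV(K_1,\dots,K_n),\qquad
  \MV(-K_1,\dots,-K_k,K_{k+1},\dots,K_n)\le\rho_{n-k}(g).
\]
\end{proposition}

\begin{proof}
Let $F=\vol(x_1K_1+\dots+x_nK_n)$. For $|p|=n$, the constant $\partial^pF$ is the
mixed volume in which $K_i$ occurs $p_i$ times. Let $f$ and $g$ be obtained from
$F$ and from $\partial_{k+1}\cdots\partial_nF$, respectively, by setting
$x_{k+1}=\dots=x_n=0$. By Theorem~\ref{thm:BH}, $g$ is admissible of order $k$,
and $V(g)=\MV(K_1,\dots,K_n)$. The form $v=\partial_1\cdots\partial_kf$ is
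positive of degree $n-k$.

Denote the reflected mixed volume by $D$. Given $p\in\N^k$ with $|p|=n$, apply
Lemma~\ref{lem:exchange} to $X=(K_1,\dots,K_k)$, to $Y=(K_{k+1},\dots,K_n)$, and
to the list $M$ that contains $K_i$ exactly $p_i$ times. There are
$\binom pa=\prod_i\binom{p_i}{a_i}$ sets $S$ for which $M_S$ contains each $K_i$
exactly $a_i$ times. Therefore
\[
  D\,\partial^pf\le\sum_{|a|=k,\ a\le p}\binom pa\,\partial^{p-a}v\;\partial^ag
  =\partial^p(gv),
\]
where the last step is the Leibniz rule. Thus $Df\preceq gv$. Applying
$\partial_1\cdots\partial_k$ gives $Dv\preceq T_gv$. Pairing both sides with the
positive left eigenvector of $T_g$ in degree $n-k$ gives $D\le\rho_{n-k}(g)$.
\end{proof}

\subsection{Removing one variable}

Until \S\ref{sec:finish}, fix an admissible form $g$ of order $k\ge2$. Write
\[
  y=(x_1,\dots,x_{k-1}),\qquad \partial'=\partial_1\cdots\partial_{k-1},\qquad
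  v^{(a)}=(\partial_k^av)|_{x_k=0}.
\]
The form $g^{(1)}$ is admissible of order $k-1$, and $V(g^{(1)})=V(g)$. We
abbreviate
\[
  T=T_g,\qquad T'=T_{g^{(1)}},\qquad \rho_d=\rho_d(g),\qquad
  \sigma_d=\rho_d(g^{(1)}).
\]
Let $u_d$ be a positive right eigenvector of $T$ in degree $d$, and let $Q_e$ be
a positive left eigenvector of $T'$ in degree $e$. For $a,b\ge0$ with
$1\le a+b\le d+1$, the form $\partial'(g^{(a)}u_d^{(b)})$ is zero or has degree
$d+1-a-b$. We may therefore define
\begin{equation}\label{eq:Z}
  Z^d_{a,b}=Q_{d+1-a-b}\bigl(\partial'(g^{(a)}u_d^{(b)})\bigr).
\end{equation}
This number is positive if $a\le k$ and $b\le d$, and it is zero otherwise. The
next two lemmas give linear identities and quadratic inequalities for these
numbers.

\begin{lemma}\label{lem:identity}
For $0\le j\le d$,
\[
  \frac{\rho_d}{\sigma_{d-j}}
  =\sum_{a=0}^{j+1}\binom{j+1}{a}\frac{Z^d_{a,j+1-a}}{Z^d_{1,j}} .
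\]
\end{lemma}

\begin{proof}
Apply $\partial_k^j$ to $\rho_du_d=\partial'\partial_k(gu_d)$ and set $x_k=0$.
This gives
\[
  \rho_d\,u_d^{(j)}=\sum_{a=0}^{j+1}\binom{j+1}a\,
  \partial'\bigl(g^{(a)}u_d^{(j+1-a)}\bigr).
\]
Now apply $Q_{d-j}$, and divide by
$Z^d_{1,j}=Q_{d-j}(T'u_d^{(j)})=\sigma_{d-j}\,Q_{d-j}(u_d^{(j)})>0$.
\end{proof}

\begin{lemma}\label{lem:hodge}
Let $a,b\ge0$ with $a+b+1\le d$, and put
\[
  A=Z^d_{a+2,b},\qquad B=Z^d_{a+1,b+1},\qquad C=Z^d_{a,b+2}.
\]
Then $AC\le B^2$. Moreover,
\begin{equation}\label{eq:hodge}
  q^2A+p^2C\le2pq\,B
\end{equation}
holds for $(p,q)=(Z^d_{a+1,b},Z^d_{a,b+1})$ and also for
$(p,q)=(Z^{d-1}_{a+1,b},Z^{d-1}_{a,b+1})$.
\end{lemma}

\begin{proof}
We approximate the eigenvectors by iteration. Let $\ell=x_1+\dots+x_k$ and
$\partial_*=\partial_1+\dots+\partial_{k-1}$. For $m\ge0$, define
\[
  u_{d,m}=T^m(\ell^d/d!),\qquad Q_{e,m}(w)=\partial_*^e\,(T')^mw,
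\]
where $w$ is a form of degree $e$ in $y$. By Theorem~\ref{thm:PF},
$\rho_d^{-m}u_{d,m}$ tends to a positive multiple of $u_d$, and
$\sigma_e^{-m}Q_{e,m}$ tends to a positive multiple of $Q_e$. Define
$Z^{d,m}_{a,b}$ by \eqref{eq:Z}, with these approximations in place of the
eigenvectors.

Introduce new variables $\alpha,\beta,z$, which $T$ and $T'$ treat as parameters.
Put
\[
  U(x_1,\dots,x_k,z)=T^m\bigl((\ell+z)^d/d!\bigr)
  =u_{d,m}+z\,u_{d-1,m}+O(z^2).
\]
With $e=d-1-a-b\ge0$, let
\[
  R(y,\alpha,\beta,z)=\partial_\alpha^a\,\partial_\beta^b\,\partial_*^e\,
  (T')^m\,\partial'\bigl(g(y,\alpha)\,U(y,\beta,z)\bigr).
\]
This form is built from Lorentzian forms by the operations in
Theorem~\ref{thm:BH}(2), so it is Lorentzian. Its degree is
$k+d-(k-1)-a-b-e=2$. Its second derivatives are constants, so we may evaluate
them at $\alpha=\beta=z=0$. This gives
\begin{align*}
  \partial_\alpha^2R&=Z^{d,m}_{a+2,b}, &
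  \partial_\alpha\partial_\beta R&=Z^{d,m}_{a+1,b+1}, &
  \partial_\beta^2R&=Z^{d,m}_{a,b+2},\\
  \partial_*\partial_\alpha R&=Z^{d,m}_{a+1,b}, &
  \partial_*\partial_\beta R&=Z^{d,m}_{a,b+1},\\
  \partial_z\partial_\alpha R&=Z^{d-1,m}_{a+1,b}, &
  \partial_z\partial_\beta R&=Z^{d-1,m}_{a,b+1}.
\end{align*}

The Hessian of $R$ has nonnegative entries and at most one positive eigenvalue.
Apply Lemma~\ref{lem:signature} of the appendix to it, with
$v_1=\partial_\alpha$ and $v_2=\partial_\beta$, first for $w=\partial_*$ and then
for $w=\partial_z$. We obtain all the asserted inequalities for the approximate
numbers.

The entries in any one row of the last display use the same approximation to a
right eigenvector and the same approximation to a left eigenvector. After
division by a common positive factor, each row therefore converges to the
corresponding row of exact numbers. The inequalities are homogeneous in each row
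separately, so they pass to the limit.
\end{proof}

\subsection{Two recursions}

The first recursion uses both choices of $(p,q)$ in Lemma~\ref{lem:hodge}.

\begin{lemma}\label{lem:recA}
For $d\ge1$,
\[
  \rho_d\le\max\{\,2\sigma_d,\ 2\rho_{d-1},\ 4\sigma_{d-1}\,\}.
\]
\end{lemma}

\begin{proof}
For $e\in\{d-1,d\}$, Lemma~\ref{lem:identity} with $j=0$ gives
\[
  \pi_e:=\frac{\sigma_e}{\rho_e}
  =\frac{Z^e_{1,0}}{Z^e_{1,0}+Z^e_{0,1}}\in(0,1].
\]
Put $A=Z^d_{2,0}$, $B=Z^d_{1,1}>0$ and $C=Z^d_{0,2}$. The same lemma with $j=1$
gives
\begin{equation}\label{eq:level1}
  \frac{\rho_d}{\sigma_{d-1}}=2+\frac{A+C}{B}.
\end{equation}
Consider the convex quadratic function
\[
  \varphi(t)=(1-t)^2A+t^2C-2t(1-t)B .
\]
Lemma~\ref{lem:hodge} with $a=b=0$ says that $\varphi(\pi_d)\le0$ and
$\varphi(\pi_{d-1})\le0$.

\smallskip\noindent
\emph{Case 1: $\pi_d\ge\frac12$.} Then $\rho_d\le2\sigma_d$.

\smallskip\noindent
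\emph{Case 2: $\pi_{d-1}\le\frac12$.} For $t=\pi_{d-1}$ we have
\[
  t^2(A+C)\le(1-t)^2A+t^2C\le2t(1-t)B .
\]
By \eqref{eq:level1}, $\rho_d/\sigma_{d-1}\le2+2(1-t)/t=2/t$. This means
$\rho_d\le2\rho_{d-1}$.

\smallskip\noindent
\emph{Case 3: $\pi_d<\frac12<\pi_{d-1}$.} Convexity gives $\varphi(\frac12)\le0$,
that is, $A+C\le2B$. By \eqref{eq:level1}, $\rho_d\le4\sigma_{d-1}$.
\end{proof}

When $d$ is much larger than $k$, a factor $2$ per degree is too expensive. The
second recursion instead chooses the index $j$ in Lemma~\ref{lem:identity}
adaptively.

\begin{lemma}\label{lem:recB}
Let $0<\theta<1$ and $c>0$. If $\sigma_e\le c\,(1-\theta)^{-e}$ for
$0\le e\le d$, then
\[
  \rho_d\le\frac{\exp(\theta^2/2)}{\theta}\;c\,(1-\theta)^{-d}.
\]
\end{lemma}

\begin{proof}
Put $\mu=1-\theta$, $\tau=\theta/\mu$ and $r=\theta\mu^d\rho_d/c$. We must show
that $\log r\le\theta^2/2$, so we assume $r>1$. For $0\le j\le d$ and
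$0\le a\le j+1$, let
\[
  \xi_{j,a}=Z^d_{a,j+1-a}\big/Z^d_{1,j}.
\]
By Lemma~\ref{lem:identity} and the hypothesis,
\begin{equation}\label{eq:levels}
  r\le\theta\mu^j\sum_{a=0}^{j+1}\binom{j+1}a\xi_{j,a}\qquad(0\le j\le d).
\end{equation}
For each $j$, the positive terms of $(\xi_{j,a})_a$ are consecutive, and
$\xi_{j,1}=1$. The sequence is log-concave by Lemma~\ref{lem:hodge}.

Since $\xi_{d,0}=0$, there is a least index $j$ with $\xi_{j,0}\le1/\tau$. Fix
this $j$. If $j=0$, then \eqref{eq:levels} gives $r\le\theta(1+1/\tau)=1$. Hence
$j\ge1$, and $s=1/\xi_{j-1,0}$ lies in $(0,\tau)$. Put
\[
  t=s/\tau\in(0,1),\qquad w(t)=\mu+\theta t=\mu(1+s),\qquad
  \lambda=\theta(j+1).
\]

\smallskip\noindent
\emph{Step 1: the index $j-1$.} Log-concavity gives $\xi_{j-1,a}\le s^{a-1}$ for
all $a$. So \eqref{eq:levels} yields
\begin{equation}\label{eq:first}
  r\le\theta\mu^{j-1}\frac{(1+s)^j}{s}=\frac{w(t)^j}{t}.
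\end{equation}

\smallskip\noindent
\emph{Step 2: the index $j$.} Write $\xi_a=\xi_{j,a}$, and set
\[
  \delta=1-s\xi_0\in[1-t,\,1],\qquad
  \eta_a=s^{a-1}\bigl(1+\delta(a-1)\bigr).
\]
Then $\eta_0=\xi_0$ and $\eta_1=\xi_1=1$. For $a\ge1$ we have $\eta_a>0$,
$\eta_a\ge s\eta_{a-1}$ and $\eta_{a+1}=2s\eta_a-s^2\eta_{a-1}$.

We claim that $\xi_{a-1}/\xi_a\ge\eta_{a-1}/\eta_a$ for every $a\ge1$ with
$\xi_a>0$. For $a=1$ this is an equality. Suppose it holds for some $a\le j$, and
that $\xi_{a+1}>0$. Then $a<k$, so
\[
  s_a=Z^d_{a,j-a}\big/Z^d_{a-1,j-a+1}=\xi_{j-1,a}/\xi_{j-1,a-1}
\]
is defined and positive. By log-concavity, $s_a\le s$. Apply \eqref{eq:hodge}
with the indices $(a-1,j-a)$ and the first choice of $(p,q)$. It reads
$\xi_{a+1}\le2s_a\xi_a-s_a^2\xi_{a-1}$. Hence
\[
  \frac{\xi_{a+1}}{\xi_a}\le2s_a-s_a^2\,\frac{\eta_{a-1}}{\eta_a}
  \le2s-s^2\,\frac{\eta_{a-1}}{\eta_a}=\frac{\eta_{a+1}}{\eta_a}.
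\]
The middle inequality holds because $x\mapsto2x-x^2\eta_{a-1}/\eta_a$ is
nondecreasing on $[0,s]$. This proves the claim. It follows that
$\xi_a\le\eta_a$ for all $a$, so \eqref{eq:levels} gives
\[
  r\le\Phi(\delta):=\theta\mu^j\sum_{a=0}^{j+1}\binom{j+1}a
  s^{a-1}\bigl(1+\delta(a-1)\bigr).
\]

The function $\Phi$ is affine, so we examine the ends of the interval $[1-t,1]$.
At $\delta=1-t$, the sequence $s^{a-1}(1+\delta(a-1))$ is positive and
log-concave, and its first two terms are $1/\tau$ and $1$. It is thus bounded by
$\tau^{a-1}$, and
\[
  \Phi(1-t)\le\theta\mu^j(1+\tau)^{j+1}/\tau=1 .
\]
Since $r>1$, we conclude that
\begin{equation}\label{eq:second}
  r\le\Phi(1)=\theta\mu^j(j+1)(1+s)^j=\lambda\,w(t)^j .
\end{equation}

\smallskip\noindent
\emph{Step 3: combining the bounds.} As $w(t)<1$, inequality \eqref{eq:second}
forces $\lambda>1$. We claim that $r\le\lambda\,w(1/\lambda)^j$. If
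$t\le1/\lambda$, this follows from \eqref{eq:second}. If $t>1/\lambda$, note that
$\log(w(t)^j/t)$ is a convex function of $\log t$ that vanishes at $t=1$. Then
\eqref{eq:first} gives $r\le\max\{1,\lambda\,w(1/\lambda)^j\}$, and the claim
follows because $r>1$.

Finally, let $h=\lambda-1>0$. We have $w(1/\lambda)=1-\theta h/\lambda$ and
$j\theta=\lambda-\theta$. Also
$\log\lambda\le\frac12(\lambda-\lambda^{-1})=h-h^2/(2\lambda)$. Therefore
\[
  \log r\le h-\frac{h^2}{2\lambda}-\frac{(\lambda-\theta)h}{\lambda}
  =\frac{\theta h-h^2/2}{\lambda}\le\frac{\theta^2}2 .\qedhere
\]
\end{proof}

\subsection{Completing the proofs}\label{sec:finish}

\begin{proposition}\label{pro:spectral}
Let $g$ be admissible of order $k\ge1$, and let $d\ge0$. Then
\begin{enumerate}
\item[\rm(a)] $\rho_d(g)\le2^{k+d-1}\,V(g)$;
\item[\rm(b)] $\rho_d(g)\le\exp(k\theta^2/2)\,\theta^{-k}(1-\theta)^{-d}\,V(g)$
for every $\theta\in(0,1)$.
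\end{enumerate}
\end{proposition}

\begin{proof}
(a) Use induction on $k+d$. The cases $d=0$ and $k=1$ follow from
\eqref{eq:base}, since $d+1\le2^d$. If $k\ge2$ and $d\ge1$, the induction
hypothesis bounds each of the three terms in Lemma~\ref{lem:recA} by
$2^{k+d-1}V(g)$.

(b) Use induction on $k$. The case $k=1$ follows from \eqref{eq:base}, since
\[
  (d+1)\,\theta(1-\theta)^d\le\theta\sum_{i=0}^d(1-\theta)^i\le1 .
\]
The induction step is Lemma~\ref{lem:recB} with
$c=\exp((k-1)\theta^2/2)\,\theta^{1-k}\,V(g)$.
\end{proof}

We now return to the two theorems of the introduction. Replacing each $K_i$ by
its sum with a small ball and using continuity, we may assume in both proofs that
all the bodies have interior points.

\mainA*

\begin{proof}
If all the signs agree, the two mixed volumes are equal. Otherwise, reorder the
bodies so that exactly the first $k$ signs are negative, where $1\le k\le n-1$.
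Proposition~\ref{pro:reduction} and Proposition~\ref{pro:spectral}(a), with
$d=n-k$, give the inequality. Together with Example~\ref{ex:simplex}, it shows
that
\[
  \binom n{\lfloor n/2\rfloor}\le\max_kG(n,k)\le2^{n-1}.
\]
The $n$th roots of both bounds tend to $2$.
\end{proof}

\mainB*

\begin{proof}
Combine Proposition~\ref{pro:reduction} with Proposition~\ref{pro:spectral}(b),
taking $d=n-k$ and $\theta=k/n$.
\end{proof}

\begin{corollary}\label{cor:compare}
For $1\le k\le n/2$,
\[
  1\le\frac{G(n,k)}{\binom nk}
  \le\sqrt{8k}\,\exp\Bigl(\min\Bigl\{\frac{k^3}{2n^2},\,
  \frac{(n-2k)^2}{n}\Bigr\}\Bigr)\le\sqrt{8k}\,(1.035)^n .
\]
\end{corollary}

\begin{proof}
The lower bound is Example~\ref{ex:simplex}. Let $x=k/n$ and
$E=n^n/(k^k(n-k)^{n-k})$. A standard consequence of Stirling's formula
\cite[Chapter~10, Lemma~7]{MS} is $E\le\sqrt{8k(n-k)/n}\,\binom nk$. From
$\log z\le z-1$ we get
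\[
  \frac1n\log\frac{2^n}{E}=x\log(2x)+(1-x)\log(2-2x)\le(1-2x)^2 .
\]
The middle inequality now follows from Theorems~\ref{thm:A} and~\ref{thm:B}. For
the last one, $x^3/2<0.034$ when $x\le0.408$, and $(1-2x)^2<0.034$ when
$0.408\le x\le\frac12$. Finally, $\exp(0.034)<1.035$.
\end{proof}

\section{Implications in root counting}\label{sec:roots}

Bernshtein's theorem \cite{Be} states that $n$ Laurent polynomials with Newton
polytopes $P_1,\dots,P_n\subset\R^n$ have at most $\MV(P_1,\dots,P_n)$ isolated
common zeros in $(\C^*)^n$, with equality for generic coefficients. Replacing
$p(x_1,\dots,x_n)$ by $p(x_1^{-1},\dots,x_n^{-1})$ reflects its Newton polytope.
Applying Theorem~\ref{thm:A} in both directions gives the following statement,
which does not depend on the supports.

\begin{proposition}
Suppose a generic system of $n$ Laurent polynomials with given supports has $N$
zeros in $(\C^*)^n$. Invert all the variables in some of the equations. Then the
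number $N'$ of zeros of the new system satisfies
\[
  2^{1-n}N\le N'\le2^{n-1}N .
\]
\end{proposition}

Reflected polytopes also arise when complex equations are solved on the compact
torus.

\begin{proposition}
Let $p_1,\dots,p_k$ be complex Laurent polynomials in $2k$ variables, with Newton
polytopes $P_1,\dots,P_k$. The map $(p_1,\dots,p_k)\colon(S^1)^{2k}\to\C^k$ has
at most
\[
  2^{2k-1}\,\MV(P_1,P_1,\dots,P_k,P_k)
\]
zeros at which its real Jacobian is nonsingular.
\end{proposition}

\begin{proof}
For $p=\sum_ac_ax^a$, put $p^*=\sum_a\bar c_ax^{-a}$. On $(S^1)^{2k}$ we have
$p^*=\bar p$. Each zero in question is therefore a simple zero of the system
$(p_1,\dots,p_k,p_1^*,\dots,p_k^*)$ in $(\C^*)^{2k}$. By Bernshtein's theorem
there are at most $\MV(P_1,\dots,P_k,-P_1,\dots,-P_k)$ such zeros. Now apply
Theorem~\ref{thm:A}.
\end{proof}

\section{Concluding remarks}\label{sec:conclusion}

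We have shown that the largest effect of reflections on a mixed volume of $n$
arbitrary convex bodies is $2^n$ up to a factor of order $\sqrt n$, as it is for
$n$ copies of one body. For a prescribed number $k\le n/2$ of reflections, our
bounds are within $O(\sqrt k)$ of the optimum when $k=O(n^{2/3})$ or
$n-2k=O(\sqrt n)$. When $k/n$ stays away from both $0$ and $\frac12$, they still
differ from $\binom nk$ by a small exponential factor.

By Proposition~\ref{pro:reduction}, the equality $G(n,k)=\binom nk$ would follow
from the estimate
\[
  \rho_d(g)\le\binom{k+d}{k}\,V(g)
\]
for all admissible forms $g$ of order $k$. This holds with equality for
$g=(x_1+\dots+x_k)^k$, where $(x_1+\dots+x_k)^d$ is a positive eigenvector. We
have not been able to prove it in general, and we leave it as a question.

\appendix

\section{Bilinear forms with one positive eigenvalue}

The following standard fact was used in Lemma~\ref{lem:hodge}.

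\begin{lemma}\label{lem:signature}
Let $\langle\cdot,\cdot\rangle$ be a real symmetric bilinear form with at most
one positive eigenvalue. Let $v_1,v_2,w$ be vectors with
$\langle v_1,v_1\rangle\ge0$ and $\langle w,w\rangle\ge0$. Put
\[
  A=\langle v_1,v_1\rangle,\quad B=\langle v_1,v_2\rangle,\quad
  C=\langle v_2,v_2\rangle,\quad p=\langle w,v_1\rangle,\quad
  q=\langle w,v_2\rangle .
\]
Then $AC\le B^2$ and $q^2A+p^2C\le2pqB$.
\end{lemma}

\begin{proof}
If $AC>B^2$, the form is positive definite on the plane spanned by $v_1$ and
$v_2$, which is impossible.

For the second inequality, let $v=qv_1-pv_2$, so that $\langle v,w\rangle=0$. We
must show that $\langle v,v\rangle\le0$. Suppose not. Then the space is
$\R v\oplus v^\perp$, and the form is negative semidefinite on $v^\perp$. Since
$w\in v^\perp$ and $\langle w,w\rangle\ge0$, the vector $w$ is orthogonal to all
of $v^\perp$. It is therefore orthogonal to the whole space. This gives $p=q=0$
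and $v=0$, a contradiction.
\end{proof}

\end{document}
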